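\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\K}{\mathcal K}
\newcommand{\N}{\mathcal N}
\newcommand{\PP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\kk}{\mathsf k}
\newcommand{\sh}[1]{\langle #1\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}

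\begin{document}

\title[Undecidability of derived equivalence]{Descent theory for tilting complexes and undecidability of derived equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is proved that no algorithm decides whether two finite-dimensional algebras over $\Q$ are derived equivalent, either over $\Q$ or over any other fixed field of characteristic zero. The problem is already undecidable for categories with a full strong exceptional collection, with one category fixed and the other varying in a single algebraic family. It is also undecidable for symmetric algebras. The main tool is a descent theorem: over an algebra graded by a free group, every rigid complex comes from the corresponding covering.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the equivalence problem for triangulated categories generated by exceptional collections. Our aim is to show that it has no algorithmic solution.

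A full strong exceptional collection is the most complete description of a derived category that the theory of semiorthogonal decompositions offers. It identifies the category with the derived category of a finite-dimensional algebra~\cite{Bo}. There are many ways to construct such collections, among them the descent theorems of A.\,Elagin~\cite{El} for equivariant categories. One then wants to know when two algebras describe the same category. Isomorphism of algebras over an algebraically closed field is decidable by elimination theory. Derived equivalence is governed by the theorem of J.\,Rickard~\cite{R1}, which asks for a tilting complex but gives no bound on its size. Complete invariants are known for special classes, for instance for gentle algebras~\cite{APS,Op}.

Our main result is Theorem~\ref{th_main}. Fix a finitely presented group with unsolvable word problem. To each word $u$ in its generators we assign, by an explicit rule, an algebra $\A_u$ given by a quiver without oriented cycles and by quadratic relations with integer coefficients. The quiver does not depend on $u$, and the relations depend on $u$ only through one $4\times4$ matrix. We prove that, over any field of characteristic zero, \emph{$\A_u$ is derived equivalent to $\A_1$ if and only if $u$ is trivial in the group}. The same holds for the trivial extensions of these algebras, which are symmetric. It follows that one cannot decide whether two exceptional collections of vector bundles on smooth projective varieties generate equivalent subcategories (Corollary~\ref{cor_geom}).

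The algebras are attached to sequences $g=(g_0,\ldots,g_m)$ of matrices. Mutations of the exceptional collection act on such sequences by Hurwitz moves (Proposition~\ref{prop_mut}), and this provides the required equivalences. The main work is to exclude all other equivalences. We show that the derived category controls the group generated by the matrices $g_ig_j^{-1}$ (Theorem~\ref{th_hol}). It is essential that this concerns the group itself, since in our examples its Zariski closure is always the same.

Here descent theory is used. By~\cite[prop.~9.3]{El}, an exceptional object preserved by an algebraic group is equivariant up to a cocycle. For a connected group, invariance of a rigid object is automatic, see~\cite{HS,Po,Ro}; we recall this in Proposition~\ref{prop_conn}. The case of $\Gm$ says that rigid complexes lift to infinite cyclic coverings. In Theorem~\ref{th_free} we extend this to coverings with an arbitrary free group. Together the two statements describe all tilting complexes over an algebra twisted by a homomorphism from a free group to $\SL_n$ (Theorem~\ref{th_twist}).

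Several ideas are borrowed. The twist is that of J.\,Zhang~\cite{Zh}. The proof of Theorem~\ref{th_free} is a tower argument, as used for $2$-complexes by J.\,Howie~\cite{Ho}; iterated abelian coverings were applied to stable quiver representations by T.\,Weist~\cite{We}. The relation between mutations over gentle algebras and Hurwitz moves is due to Chang, Haiden and Schroll~\cite{CHS}. The matrix groups are the fibre products of K.\,Mihailova~\cite{Mi}, which Liberman and Teicher~\cite{LT} used to prove that Hurwitz equivalence is undecidable.

We do not settle the decidability of derived equivalence for smooth projective varieties themselves, or for algebras over a finite field. Nor do we settle whether the existence of a full exceptional collection is decidable.

\section{Preliminaries}

The base field $\kk$ has characteristic zero. Categories and functors are $\kk$-linear.

We call a category $\A$ \emph{basic} if it has finitely many objects, these are pairwise non-isomorphic, all spaces $\A(E,E')$ of morphisms are finite-dimensional, and all endomorphism algebras are local. We do not distinguish $\A$ from the finite-dimensional algebra $\bigoplus\A(E,E')$.

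By a \emph{complex over $\A$} we mean a bounded complex whose terms are finite direct sums of objects of $\A$. We write $\Hom^\bullet(T,T')$ for the complex of morphisms and $\K(\A)$ for the homotopy category. The latter is the category of perfect complexes of $\A$-modules. If all endomorphism algebras equal $\kk$ and the objects can be ordered so that nonzero morphisms only go forward, then $\A$ is called \emph{directed}. In this case its objects form a full strong exceptional collection in $\K(\A)=\D^b(\operatorname{mod}\A)$.

\begin{definition}
A complex $T$ is \emph{rigid} if $H^1\End^\bullet(T)=0$. It is \emph{tilting} if $H^i\End^\bullet(T)=0$ for all $i\ne0$ and the direct summands of $T$ generate $\K(\A)$ as a triangulated category.
\end{definition}

The \emph{trivial extension} $\A^+$ has the same objects as $\A$, and
$$\A^+(E,E')=\A(E,E')\oplus\A(E',E)^*.$$
The second summands form the bimodule dual to $\A$, and they multiply to zero. The algebra $\A^+$ is symmetric.

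We use the following known facts.

\begin{theorem}\label{th_known}
Let $\A$ and $\A'$ be basic categories.
\begin{enumerate}
\item \textup{(\cite{R1})} They are derived equivalent if and only if there is a tilting complex $\bigoplus_{E\in\A'}T_E$ over $\A$ such that the full subcategory of $\K(\A)$ on the objects $T_E$ is isomorphic to $\A'$.
\item \textup{(\cite{R2})} If they are derived equivalent, then so are $\A^+$ and $\A'^+$.
\item \textup{(\cite{Ke})} If $T$ is tilting, then $\Hom^\bullet(T,-)$ is a fully faithful functor from $\K(\A)$ to the derived category of the dg algebra $\End^\bullet(T)$.
\end{enumerate}
\end{theorem}

In (1) we may remove contractible summands and assume that each $T_E$ is indecomposable as a complex. By (1), derived equivalence is preserved under extension of the base field.

Let $\Gamma$ be a group with unit $e$. A \emph{$\Gamma$-grading} on a category is a decomposition of its spaces of morphisms into components indexed by $\Gamma$, such that $\deg(f\circ f')=\deg f\cdot\deg f'$ and identity morphisms have degree $e$. The word ``degree'' refers to this grading, unless we say ``cohomological degree''. An \emph{action} of an algebraic group $G$ on a category fixes the objects and consists of rational representations on the spaces of morphisms, compatible with composition. If a grading is present, the action is required to preserve it.

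\begin{remark}\label{rem_nil}
Suppose $\A$ is basic and $\Gamma$ is torsion-free. Then a homogeneous endomorphism of degree $\delta\ne e$ is nilpotent, because only finitely many degrees occur. Since endomorphism algebras are local, a sum of such endomorphisms is not invertible.
\end{remark}

Suppose $\A$ has a $\Gamma$-grading and a $G$-action (either group may be trivial). Denote by $\PP$ the category of finite direct sums of symbols $E\sh s\otimes W$, where $E\in\A$, $s\in\Gamma$, and $W$ is a finite-dimensional rational representation of $G$. Its morphisms are
$$\PP(E\sh s\otimes W,\,E'\sh{s'}\otimes W')=\A(E,E')\otimes\Hom(W,W').$$
The group $G$ acts diagonally, and $\A(E,E')_\delta\otimes\Hom(W,W')$ is given the degree $s'\delta s^{-1}$. If the grading and the action are forgotten, a complex in $\PP$ becomes a complex over $\A$.

\begin{definition}
A bounded complex in $\PP$ is \emph{graded} if its differential has degree $e$. It is \emph{equivariant} if its differential is $G$-invariant.
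\end{definition}

\section{Descent for rigid complexes: connected groups}

In this section and the next one, $\kk$ is algebraically closed. The following statement is essentially known (compare~\cite{El,HS,Po,Ro}). We prove it in the form we need.

\begin{prop}\label{prop_conn}
Let $G$ act on a basic category $\A$, and let $T$ be a rigid complex over $\A$.
\begin{enumerate}
\item If $G$ is connected, semisimple and simply connected, then $T$ is isomorphic to an equivariant complex.
\item If $G=\Gm$, the same holds after composing the action with $t\mapsto t^l$ for some $l>0$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $d$ be the differential of $T$, and let $Y$ be the affine scheme of all differentials on the terms $T^j$. The connected group $U=\prod_j\operatorname{Aut}(T^j)$ acts on $Y$ by conjugation. The group $G$ acts on $U$ and on $Y$ through the entries of matrices, so $U\rtimes G$ acts on $Y$.

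The Zariski tangent space to $Y$ at $d$ is the space of $1$-cocycles in $\End^\bullet(T)$. The tangent space to the orbit $Ud$ is the space of $1$-coboundaries. These spaces coincide, so $Ud$ is open, and its closure is an irreducible component of $Y$. The connected group $G$ preserves this component, and hence its unique open $U$-orbit. Therefore the stabilizer $S\subset U\rtimes G$ of $d$ maps onto $G$.

In case (1) the surjection $\operatorname{Lie}S\to\operatorname{Lie}G$ splits by Levi's theorem. Since $G$ is simply connected, the splitting integrates to a section $G\to S$. In case (2) a maximal torus of $S$ maps onto $\Gm$, so some cocharacter of $S$ lifts $t\mapsto t^l$ with $l>0$.

In both cases we obtain a rational action of $G$ on the projective modules $M^j=\Hom(-,T^j)$. It is compatible with the action on $\A$ and commutes with $d$. By complete reducibility, for each object $E$ we can choose an invariant complement $W^j_E$ to $(\operatorname{rad}M^j)(E)$ in $M^j(E)$. The induced map $\bigoplus_EE\otimes W_E^j\to T^j$ is equivariant. It is an isomorphism because it is a projective cover.
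\end{proof}

\section{Descent for rigid complexes: free groups}

A grading by $\Z$ is the same thing as an action of $\Gm$. A grading by a non-abelian group does not come from an algebraic group in this way. We treat it by passing to infinite cyclic coverings repeatedly.

\begin{theorem}\label{th_free}
Let $\A$ be a basic category graded by a free group $\Gamma$. Then every rigid complex $T$ over $\A$ is isomorphic to a graded complex.
\end{theorem}

\begin{proof}
Direct summands of a rigid complex are rigid, so we may assume that $T$ is indecomposable as a complex.

For a $\Gamma$-set $\Omega$, let $\A_\Omega$ be the category with objects $(E,\omega)$, where $E\in\A$ and $\omega\in\Omega$, and with morphisms
$$\A_\Omega\bigl((E,\omega),(E',\omega')\bigr)=\bigoplus_{\delta\omega=\omega'}\A(E,E')_\delta.$$
A \emph{lift} of $T$ is a complex $T'$ over some $\A_\Omega$ whose image over $\A$ is isomorphic to $T$ as a complex. Lifts exist: take $\Omega$ to be a point.

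For any lift, $\End^\bullet(T')$ is a subcomplex of $\End^\bullet(T)$. The homogeneous matrix entries with $\delta\omega\ne\omega'$ span a complementary subspace. This subspace is stable under composition on either side with morphisms of $\A_\Omega$, so it is a subcomplex. Hence every lift is rigid.

Choose a lift $T'$ with $\dim\End^\bullet(T')$ minimal. Let $\cS\subset\A_\Omega$ be the full subcategory on the objects occurring in $T'$. It is $\Gamma$-graded, and it is basic by Remark~\ref{rem_nil}. Consider the finite graph whose vertices are the objects of $\cS$, with an edge $a\to a'$ labelled $\delta$ whenever $\cS(a,a')_\delta\ne0$. This graph is connected, since $T$ is indecomposable.

Choose a spanning tree. There are elements $s(a)\in\Gamma$ such that the element
$$\eta=s(a')\,\delta\,s(a)^{-1},$$
attached to an edge $a\to a'$ with label $\delta$, equals $e$ for all edges of the tree. Let $\Gamma_1\subset\Gamma$ be the subgroup generated by the elements $\eta$ of all edges. If $\Gamma_1$ is trivial, replace each summand $a=(E,\omega)$ of $T'$ by $E\sh{s(a)}$. This gives the required graded complex.

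Suppose $\Gamma_1$ is nontrivial. It is free, so there is a nonzero homomorphism $\chi\colon\Gamma_1\to\Z$. Give the morphisms corresponding to an edge the \emph{weight} $\chi(\eta)$. Weights add under composition, so they define an action of $\Gm$ on $\cS$. Apply Proposition~\ref{prop_conn}(2). After replacing $\chi$ by a positive multiple and $T'$ by an isomorphic complex, we may mark the summands of $T'$ with integers so that the following holds: each component of the differential from a marked summand $(a,w)$ to a marked summand $(a',w')$ has weight $w'-w$.

Let $\Theta$ be the quotient of $\Gamma\times\Z$ by the relations $[\gamma\eta,w]=[\gamma,w+\chi(\eta)]$ for $\eta\in\Gamma_1$. The group $\Gamma$ acts on $\Theta$ on the left. Put $\theta(a,w)=[s(a)^{-1},w]$. For an edge $a\to a'$ with label $\delta$ we have
$$\delta\,\theta(a,w)=[s(a')^{-1}\eta,w]=\theta(a',w+\chi(\eta)).$$
This equals $\theta(a',w')$ exactly when the edge has weight $w'-w$.

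Now replace each marked summand $(a,w)$, where $a=(E,\omega)$, by the object $(E,(\omega,\theta(a,w)))$ of $\A_{\Omega\times\Theta}$. We get a new lift $T''$. The space $\End^\bullet(T'')\subset\End^\bullet(T')$ is spanned by the entries $(a,w)\to(a',w')$ of weight $w'-w$. By minimality it is the whole of $\End^\bullet(T')$.

Choose one marked summand $(a,w(a))$ for each vertex $a$. Then every edge $a\to a'$ has weight $w(a')-w(a)$. The edges of the tree have weight zero, so the function $w$ is constant. Thus all edges have weight zero, which contradicts $\chi\ne0$.
\end{proof}

\section{Tilting complexes over twisted categories}

In this section we combine the two descent statements. Let $\A$ be a category with a $\Gamma$-grading and a $G$-action, where $\Gamma$ is a free group. Let $\rho\colon\Gamma\to G(\kk)$ be a homomorphism.

\begin{definition}[compare~\cite{Zh}]
The \emph{twist} $\A^\rho$ has the same objects and the same graded spaces of morphisms as $\A$. Its composition is
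\begin{equation}\label{eq_twist}
f*f'=f\circ\rho(\delta)(f')\qquad\text{for $f$ of degree $\delta$.}
\end{equation}
\end{definition}

Associativity is immediate. Note that
\begin{equation}\label{eq_same}
f*f'=f\circ f'\quad\text{if $f$ has degree $e$ or if $f'$ is $G$-invariant.}
\end{equation}
From now on $\A$ is basic. Its radical is homogeneous by Remark~\ref{rem_nil}, and it is $G$-invariant. So it is also a nilpotent ideal in $\A^\rho$, with the same quotient, and $\A^\rho$ is basic.

The category $\PP$ can be twisted too, and $\A^\rho$ is a full subcategory of $\PP^\rho$. By~\eqref{eq_same}, in $\PP^\rho$ the identity of $E$ is still an isomorphism $E\to E\sh s$ of degree $s$. Likewise $E\sh s\otimes W$ is still a direct sum of copies of $E\sh s$, by morphisms of degree $e$. Thus graded complexes over $\A^\rho$ are, up to isomorphism, the complexes in $\PP^\rho$ with differential of degree $e$. Morphisms of degree $e$ compose in the same way in $\PP$ and in $\PP^\rho$. Therefore each graded complex $T$ over $\A$ defines a graded complex $T^\rho$ over $\A^\rho$, and all graded complexes over $\A^\rho$ arise in this way up to isomorphism.

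\begin{lemma}\label{lem_hom}
Let $T$ and $M$ be graded complexes over $\A$, with $T$ equivariant. Then $\Hom^\bullet(T^\rho,M^\rho)=\Hom^\bullet(T,M)$ as complexes.

Let $\B\subset\K(\A)$ be the full subcategory on some graded equivariant complexes $T_i$. Then $\B$ has a $\Gamma$-grading and a $G$-action, and the full subcategory of $\K(\A^\rho)$ on the complexes $T_i^\rho$ is $\B^\rho$.
\end{lemma}

\begin{proof}
By~\eqref{eq_same} we have $d_M*f=d_M\circ f$ and $f*d_T=f\circ d_T$. This proves the first statement. If $M$ is also equivariant, then the differential of $\Hom^\bullet(T,M)$ preserves the grading and commutes with $G$. So the grading, the action and formula~\eqref{eq_twist} pass to cohomology.
\end{proof}

\begin{theorem}\label{th_twist}
Suppose $\kk$ is algebraically closed, and $G$ is connected, semisimple and simply connected. Then every rigid complex over $\A^\rho$ is isomorphic to $T^\rho$ for a graded equivariant complex $T$ over $\A$.

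In particular, every basic category derived equivalent to $\A^\rho$ has the form $\B^\rho$, with the same $\Gamma$, $G$ and $\rho$.
\end{theorem}

\begin{proof}
By Theorem~\ref{th_free}, the given complex is isomorphic to $T^\rho$, where $T$ is a graded complex whose terms are sums of objects $E\sh s$. Let $\cS$ be the category formed by the objects $E\sh s$ occurring in $T$ and the morphisms of degree $e$ between them. It is basic by Remark~\ref{rem_nil}, and $G$ acts on it.

The endomorphism complex of $T$ over $\cS$ is the degree $e$ part of $\End^\bullet(T^\rho)$. This part is a direct summand, so $T$ is rigid over $\cS$. By Proposition~\ref{prop_conn}(1), $T$ is isomorphic over $\cS$ to an equivariant complex. This proves the first statement. The second follows from Theorem~\ref{th_known}(1) and Lemma~\ref{lem_hom}.
\end{proof}

We will apply this to trivial extensions. Extend the grading to $\A^+$ by giving the degree $\delta^{-1}$ to the dual of a component of degree $\delta$. Let $G$ act on the dual spaces contragrediently.

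\begin{lemma}\label{lem_triv}
There is an isomorphism $(\A^+)^\rho\cong(\A^\rho)^+$.
\end{lemma}

\begin{proof}
For an endomorphism $(f,\varphi)$ in $\A^+$ put $\tau(f,\varphi)=\varphi(\mathrm{id})$. The functional $\tau$ is $G$-invariant, vanishes in degrees other than $e$, and satisfies $\tau(b\circ b')=\tau(b'\circ b)$. For $b,b'$ of degrees $\delta,\delta^{-1}$ we get
$$\tau(b*b')=\tau(b\circ\rho(\delta)b')=\tau(\rho(\delta)^{-1}b\circ b')=\tau(b'*b).$$
The category $(\A^+)^\rho$ is the direct sum of $\A^\rho$ and an ideal of square zero. The pairing $\tau(\varphi*f)$ between this ideal and $\A^\rho$ is perfect. By the symmetry just proved, it identifies the ideal with the bimodule dual to $\A^\rho$.
\end{proof}

\section{Exceptional collections associated with a sequence of matrices}

In this section we introduce our algebras and compute some of their mutations. The field $\kk$ is arbitrary of characteristic zero. Fix $m\ge2$ and $n\ge3$, and put $V=\kk^n$ and $G=\SL(V)$.

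\begin{definition}
Let $g=(g_0,\ldots,g_m)$ be a sequence in $G(\kk)$. The category $\A(g)$ has objects $P_0,\ldots,P_m,Q_0,\ldots,Q_m$. It is generated by arrows
$$x,y\colon P_i\to P_{i+1},\qquad x,y\colon Q_i\to Q_{i+1},\qquad v\colon P_i\to Q_i\quad(v\in V),$$
the last of which depend linearly on $v$. The relations are
\begin{equation}\label{eq_rel}
xy=yx=0,\qquad xv=vx,\qquad yv=(g_{i+1}g_i^{-1}v)\,y,
\end{equation}
where the last two are relations between morphisms $P_i\to Q_{i+1}$. The \emph{holonomy group} $H(g)\subset G(\kk)$ is the subgroup generated by all $g_ig_j^{-1}$.
\end{definition}

The category $\A(g)$ is directed, so $(P_0,\ldots,P_m,Q_0,\ldots,Q_m)$ is a full strong exceptional collection. We call it \emph{standard}.

Let us present $\A(g)$ as a twist. For a sequence $\gamma=(\gamma_0,\ldots,\gamma_m)$ in a free group $\Gamma$, let $\N(\gamma)$ be the category with objects $E_0,\ldots,E_m$, arrows $x,y\colon E_i\to E_{i+1}$ and relations $xy=yx=0$. For $i<j$ the space $\Hom(E_i,E_j)$ has the basis $X=x^{j-i}$, $Y=y^{j-i}$. We grade it by
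$$\deg X=e,\qquad\deg Y=\gamma_j\gamma_i^{-1}.$$
Let $\C(\gamma)$ be the tensor product of $\N(\gamma)$ with the directed category on two objects $P,Q$ in which $\Hom(P,Q)=V$. We place $V$ in degree $e$ and let $G$ act through $V$. Then for any homomorphism $\rho\colon\Gamma\to G(\kk)$
\begin{equation}\label{eq_pres}
\C(\gamma)^\rho\cong\A(\rho(\gamma_0),\ldots,\rho(\gamma_m)).
\end{equation}
Indeed, the left side is generated by $x,y,v$, and they satisfy~\eqref{eq_rel}. These relations reduce every path to zero or to one of the forms $x^l$, $y^l$, $vx^l$, $vy^l$, so there are no further relations.

The category $\A(g)$ does not change if all $g_i$ are multiplied on the right by the same matrix. Take $\Gamma$ free on $\gamma_1,\ldots,\gamma_m$, and put $\gamma_0=e$ and $\rho(\gamma_i)=g_ig_0^{-1}$. Then
\begin{equation}\label{eq_univ}
\A(g)\cong\C(\gamma)^\rho,\qquad\rho(\Gamma)=H(g).
\end{equation}

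\begin{definition}
A \emph{Hurwitz move} replaces two adjacent terms $(s,t)$ of a sequence by $(t,ts^{-1}t)$. We write $g\sim g'$ if $g'$ is obtained from $g$ by Hurwitz moves and their inverses.
\end{definition}

\begin{prop}\label{prop_mut}
If $g\sim g'$, then the standard collection of $\A(g)$ can be mutated into a full strong exceptional collection whose category of morphisms is isomorphic to $\A(g')$. In particular, $\A(g)$ and $\A(g')$ are derived equivalent.
\end{prop}

\begin{proof}
Mutations are invertible, so it suffices to treat one move, at the places $i,i+1$. Consider the complex over $\N(\gamma)$
$$R=\Bigl[E_i\sh s\xrightarrow{(x,y)}E_{i+1}\sh s\oplus E_{i+1}\Bigr],\qquad s=\gamma_{i+1}\gamma_i^{-1},$$
placed in cohomological degrees $-1,0$. It is graded, and it is the right mutation of $E_i$ through $E_{i+1}$. So
\begin{equation}\label{eq_new}
(E_0,\ldots,E_{i-1},E_{i+1},R,E_{i+2},\ldots,E_m)
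\end{equation}
is a full exceptional collection. We compute the morphisms involving $R$.

The complex $\Hom^\bullet(E_{i+1},R)$ is spanned by the two inclusions $y'=(1,0)$ and $x'=(0,1)$. Their degrees are $s$ and $e$.

For $j<i$ the differential of $\Hom^\bullet(E_j,R)$ sends $X$ to $(X,0)$ and $Y$ to $(0,Y)$. So the cohomology lies in cohomological degree zero and has the basis $x'X=(0,X)$, $y'Y=(Y,0)$. In cohomology we have $y'X=x'Y=0$.

For $j>i+1$ the differential of $\Hom^\bullet(R,E_j)$ is $(f_1,f_2)\mapsto\pm(f_1x+f_2y)$. It is surjective, and its kernel has the basis $X'=(0,X)$, $Y'=(Y,0)$. The degrees of $X'$ and $Y'$ are $e$ and $\gamma_j\gamma_{i+1}^{-1}s^{-1}$. We have $X'x'=X$, $Y'y'=Y$ and $X'y'=Y'x'=0$.

Hence the collection~\eqref{eq_new} is strong, and its graded category of morphisms is $\N(\gamma')$. Here $\gamma'$ differs from $\gamma$ in the terms
$$\gamma'_i=\gamma_{i+1},\qquad\gamma'_{i+1}=s\gamma_{i+1}=\gamma_{i+1}\gamma_i^{-1}\gamma_{i+1}.$$

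Tensor the objects~\eqref{eq_new} with $P$ and with $Q$. We get graded equivariant complexes over $\C(\gamma)$, which form a strong collection with category of morphisms $\C(\gamma')$. Their twists are obtained from the standard collection of $\A(g)$ by mutating the pairs $(P_i,P_{i+1})$ and $(Q_i,Q_{i+1})$. By Lemma~\ref{lem_hom} they form a strong collection with category of morphisms $\C(\gamma')^\rho$. This is $\A(g')$ by~\eqref{eq_pres}, since Hurwitz moves commute with $\rho$ and with right multiplication.
\end{proof}

The next lemma supplies enough Hurwitz moves for our purpose.

\begin{lemma}\label{lem_push}
Let $H\subset G(\kk)$ be generated by $b_1,\ldots,b_p$. Let $h$ be a sequence consisting of $1$, all $b_i$ and all products $b_ib_j$. Then $(h,1,1)\sim(h,c,c)$ for every $c\in[H,H]$.
\end{lemma}

\begin{proof}
For any matrices $c$ and $t$, two Hurwitz moves give
$$(t,c,c)\sim(c,ct^{-1}c,c)\sim(c,c,t).$$
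So a pair of equal terms can be carried to any place without changing any term. Two further moves give
$$(c,c,t)\sim(c,t,tc^{-1}t)\sim(t,tc^{-1}t,tc^{-1}t).$$
Thus the class of $(h,c,c)$ is unchanged when $c$ is replaced by $tc^{-1}t$, for any term $t$ of $h$. Since $1$ is a term, it is also unchanged when $c$ is replaced by $tct$.

Let $L\subset H\times H$ be generated by the pairs $(t,t^{-1})$, where $t$ runs over the terms of $h$. We have shown that the class of $(h,c,c)$ is unchanged under $c\mapsto t_1ct_2^{-1}$ for all $(t_1,t_2)\in L$. The group $L$ contains the elements
$$(b_i,b_i^{-1})\,(b_j,b_j^{-1})\,\bigl(b_ib_j,(b_ib_j)^{-1}\bigr)^{-1}=(1,b_i^{-1}b_j^{-1}b_ib_j).$$
The second projection $L\to H$ is onto, so $L\cap(1\times H)$ is normal in $1\times H$. Therefore $L$ contains $1\times[H,H]$, and the lemma follows.
\end{proof}

\section{The holonomy group and the derived category}

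In this section $\kk$ is algebraically closed. We use Theorem~\ref{th_twist} to obtain a necessary condition for derived equivalence. For a subgroup $H\subset G(\kk)$, denote by $H^\vee$ its image under the inverse transpose.

\begin{theorem}\label{th_hol}
Let $g,g'\in G(\kk)^{m+1}$. Suppose that $\A(g)^+$ and $\A(g')^+$ are derived equivalent. Then there is $z\in\GL(V)$ such that
$$z^{-1}H(g')z\subset\kk^*\cdot H(g)\qquad\text{or}\qquad z^{-1}H(g')z\subset\kk^*\cdot H(g)^\vee.$$
\end{theorem}

By Theorem~\ref{th_known}(2), the conclusion also holds when $\A(g)$ and $\A(g')$ are derived equivalent.

\begin{proof}
By~\eqref{eq_univ} and Lemma~\ref{lem_triv}, we have $\A(g)^+\cong(\C(\gamma)^+)^\rho$ with $\rho(\Gamma)=H(g)$. By Theorem~\ref{th_twist}, the equivalence is given by a tilting complex $T^\rho$, where $T$ is a direct sum of graded equivariant complexes, one for each object of $\A(g')^+$.

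By Lemma~\ref{lem_hom}, each space of morphisms of $\A(g')^+$ then acquires a $\Gamma$-grading and a $G$-action. These spaces carry two graded compositions, related by~\eqref{eq_twist}. One is the composition of $\A(g')^+$, which we denote by $*$. The other, denoted by $\circ$, is $G$-equivariant.

Recall that every representation of $G=\SL_n$ of dimension less than $n$ is trivial. A representation of dimension $n$ is trivial or isomorphic to $V$ or $V^*$. Since $n\ge3$, the group $G$ acts trivially on the two-dimensional spaces $\Hom(P_i,P_{i+1})$ and $\Hom(Q_i,Q_{i+1})$, and on the two-dimensional endomorphism algebras of $\A(g')^+$.

\emph{Step 1. The arrows $x,y\colon Q_i\to Q_{i+1}$ are homogeneous.}
Two nonzero composable elements $ax+by$ and $a'x+b'y$ have product $a'a\,x^2+b'b\,y^2$. It vanishes only if one of them is a multiple of $x$ and the other is a multiple of $y$.

The free group $\Gamma$ has a total order invariant under left and right multiplication. If a product vanishes, then so do the product of the top homogeneous components and the product of the bottom ones. Since $m\ge2$, the arrow $x$ has zero product with a neighbouring arrow $y$. Hence its top and bottom components lie in $\kk x\cup\kk y$.

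Suppose $x$ is not homogeneous. The space has dimension two, so $x$ is the sum of these two components, and they are linearly independent. Then $x=ax+by$ with $ab\ne0$, which is impossible. The argument for $y$ is the same.

\emph{Step 2. Comparison of the spaces $V_i=\Hom(P_i,Q_i)$.}
Define isomorphisms $\alpha_i,\beta_i\colon V_i\to V_{i+1}$ by
$$x*v=\alpha_i(v)*x,\qquad y*v=\beta_i(v)*y.$$
Under the defining identifications $V_i=V$, relations~\eqref{eq_rel} say that $\alpha_i=1$ and $\beta_i=g'_{i+1}g_i'^{-1}$. So $H(g')$, viewed in $\GL(V_0)$, is generated by the operators
\begin{equation}\label{eq_gen}
(\alpha_i\cdots\alpha_0)^{-1}\,\beta_i\,(\alpha_{i-1}\cdots\alpha_0).
\end{equation}

Let $\xi_i$ and $\eta_i$ be the degrees of $x,y\colon Q_i\to Q_{i+1}$. Then $x*v=x\circ\rho(\xi_i)v$, while $\alpha_i(v)*x=\alpha_i(v)\circ x$ by~\eqref{eq_same}. So the map $\alpha_i^0=\alpha_i\,\rho(\xi_i)^{-1}$ satisfies
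$$x\circ v=\alpha_i^0(v)\circ x.$$
Both arrows $x$ are invariant, and composition with $x$ on the right is injective on $V_{i+1}$. Hence $\alpha_i^0$ is $G$-equivariant. In the same way $\beta_i^0=\beta_i\,\rho(\eta_i)^{-1}$ is $G$-equivariant. In particular, all representations $V_i$ are isomorphic.

\emph{Step 3. The representation $V_0$ is not trivial.}
Suppose it is trivial. Then all generators of $\A(g')$ are invariant. By~\eqref{eq_same}, all morphisms of the subcategory $\A(g')\subset\A(g')^+$ are invariant.

Let $E\ne E'$ be objects with $\A(g')(E,E')\ne0$. The composition
$$\A(g')^+(E',E)\times\A(g')(E,E')\to\A(g')^+(E,E)$$
is non-degenerate. By~\eqref{eq_same} it agrees with $\circ$, so it is equivariant. Hence $G$ acts trivially on $\A(g')^+(E',E)$ as well. Thus $G$ acts trivially on all cohomology of $\End^\bullet(T^\rho)$.

By~\eqref{eq_same}, the invariants form a dg subalgebra $I\subset\End^\bullet(T^\rho)$. Since $G$ is reductive, this inclusion is a quasi-isomorphism.

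For $0\ne v\in V$ consider the graded complex $M_v=[P_0\xrightarrow{v}Q_0]$ over $\C(\gamma)^+$. An element $t\in G(\kk)$ defines an isomorphism of complexes
$$\Hom^\bullet(T,M_v)\to\Hom^\bullet(T,M_{tv}).$$
By Lemma~\ref{lem_hom} and~\eqref{eq_same}, it is an isomorphism of right dg $I$-modules
$$\Hom^\bullet(T^\rho,M_v^\rho)\to\Hom^\bullet(T^\rho,M_{tv}^\rho).$$
Theorem~\ref{th_known}(3) now gives $M_v^\rho\cong M_{tv}^\rho$ in $\K(\A(g)^+)$.

The differentials of these two complexes lie in the radical, so they are isomorphic as complexes. Automorphisms of $P_0$ and $Q_0$ act on $\Hom(P_0,Q_0)$ by scalars. Hence $tv$ is proportional to $v$ for all $t$ and $v$, which is false.

\emph{Step 4. Conclusion.}
By Step 3, the representation $r\colon G\to\GL(V_0)$ is isomorphic to $V$ or $V^*$. Identify all $V_i$ with $V_0$ by means of the maps $\alpha_i^0$. By Schur's lemma each $\beta_i^0$ becomes a scalar. So $\alpha_i\in r(H(g))$ and $\beta_i\in\kk^*\cdot r(H(g))$. The generators~\eqref{eq_gen} of $H(g')$ therefore lie in $\kk^*\cdot r(H(g))$. This is the assertion of the theorem.
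\end{proof}

\section{Undecidability of derived equivalence}

In this section we choose the matrices and prove the main theorem.

By the theorem of Novikov and Boone~\cite{No,Bn}, there is a finitely presented group
$$\Pi=\langle a_1,\ldots,a_d\mid r_1,\ldots,r_q\rangle$$
for which no algorithm decides whether a word represents the unit. Let $F$ be the free group on $a_0,a_1,\ldots,a_d$, and let $N\subset F$ be the normal closure of $r_1,\ldots,r_q$. Then $N$ is nontrivial, and $F/N$ is the free product of $\Pi$ with the infinite cyclic group generated by $a_0$.

The matrices $\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$ generate a free subgroup of rank two and of finite index in $\SL_2(\Z)$. A subgroup of index $d$ in it is free of rank $d+1$. So we may fix an embedding of $F$ in $\SL_2(\Z)$ as a subgroup of finite index. Note that $-1\notin F$.

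Embed $\SL_2\times\SL_2$ in $\SL_4$ by block-diagonal matrices. Following~\cite{Mi}, put
$$H=\{(s,t)\in F\times F\mid s^{-1}t\in N\}\subset\SL_4(\Z).$$
This group is generated by the finitely many elements $(a_i,a_i)$ and $(1,r_j)$.

\begin{lemma}\label{lem_group}
Let $\kk$ be algebraically closed. Let $w\in F$, and let $H'$ be the group generated by $H$ and $(1,w)$. Suppose that for some $z\in\GL_4(\kk)$ the group $z^{-1}H'z$ lies in $\kk^*\cdot H$ or in $\kk^*\cdot H^\vee$. Then $w\in N$.
\end{lemma}

\begin{proof}
The inverse transpose is an inner automorphism of $\SL_2\times\SL_2$, so we may assume that $z^{-1}H'z\subset\kk^*\cdot H$. Comparing determinants, we get $z^{-1}H'z\subset\mu_4\cdot H$.

Let $N'$ be the normal closure of $N$ and $w$ in $F$. Since $H'$ contains the diagonal of $F\times F$, it contains $N'\times N'$.

The group $F$ is Zariski dense in $\SL_2$. The closure of $N$ is therefore an infinite normal subgroup of $\SL_2$, so $N$ is dense too. Hence both $H$ and $H'$ are dense in $\SL_2\times\SL_2$. It follows that conjugation by $z$ defines an automorphism $\psi$ of $\SL_2\times\SL_2$. The only scalar matrices in this group are $\pm1$, so $\psi(H')\subset\pm H$.

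The automorphism $\psi$ maps one of the two factors onto the first factor. Denote the resulting automorphism of $\SL_2$ by $\psi_1$. Both projections of $H'$ equal $F$, and $\pm H$ meets $\SL_2\times1$ in $N\times1$. Therefore
$$\psi_1(F)\subset\pm F,\qquad\psi_1(N')\subset N\subset N'.$$

Since $\psi_1$ maps the dense set $F$ to rational points, it is defined over $\Q$. So it is conjugation by an element of $\PGL_2(\Q)$. The image of $F$ in $\PGL_2(\mathbb R)$ is a lattice, and conjugation preserves covolume. Hence $\psi_1$ maps this lattice onto itself.

The normalizer of a lattice in $\PGL_2(\mathbb R)$ is discrete, so it contains the lattice with finite index. Thus some power $\psi_1^l$ with $l\ge1$ is conjugation by an element of $F$. We get
$$N'=\psi_1^l(N')\subset\psi_1(N')\subset N,$$
and so $w\in N$.
\end{proof}

Let $h$ be the sequence of Lemma~\ref{lem_push}, formed from the above generators of $H$. For a word $u$ in $a_1^{\pm1},\ldots,a_d^{\pm1}$ put
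$$c_u=(1,[a_0,u])\in\SL_4(\Z),\qquad\A_u=\A(h,c_u,c_u).$$
The empty word gives $\A_1=\A(h,1,1)$. The structure constants of $\A_u$ are integers computable from $u$. The quiver and the dimension of $\A_u$ do not depend on $u$.

\begin{theorem}\label{th_main}
Let $\kk$ be any field of characteristic zero. For a word $u$ the following conditions are equivalent:
\begin{enumerate}
\item $u$ represents the unit of $\Pi$;
\item the standard collection of $\A_1$ can be mutated into a full strong exceptional collection with endomorphism algebra $\A_u$;
\item the directed algebras $\A_u$ and $\A_1$ are derived equivalent over $\kk$;
\item the symmetric algebras $\A_u^+$ and $\A_1^+$ are derived equivalent over $\kk$.
\end{enumerate}
Consequently, no algorithm decides whether a directed algebra, given by rational structure constants, is derived equivalent over $\kk$ to the fixed algebra $\A_1$. The same is true for symmetric algebras and the fixed algebra $\A_1^+$.
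\end{theorem}

\begin{proof}
$1\Rightarrow2$. If $u\in N$, then $(1,u)\in H$. So
$$c_u=[(a_0,a_0),(1,u)]\in[H,H].$$
Apply Lemma~\ref{lem_push} and Proposition~\ref{prop_mut}.

$2\Rightarrow3\Rightarrow4$. These follow from parts (1) and (2) of Theorem~\ref{th_known}.

$4\Rightarrow1$. We may assume that $\kk$ is algebraically closed. The sequence $h$ contains the term $1$. So the holonomy group of $(h,1,1)$ is $H$, and that of $(h,c_u,c_u)$ is generated by $H$ and $c_u$. By Theorem~\ref{th_hol} and Lemma~\ref{lem_group}, we have $[a_0,u]\in N$. In the free product $F/N$ the element $a_0$ commutes with no nontrivial element of $\Pi$. Hence $u$ is trivial in $\Pi$.

Finally, an algorithm deciding (3) or (4) would solve the word problem in $\Pi$.
\end{proof}

\begin{remark}
All the categories $\D^b(\operatorname{mod}\A_u)$ have a semiorthogonal decomposition into the same two components, generated by the objects $P_i$ and by the objects $Q_i$. Only the gluing depends on $u$. Theorem~\ref{th_main} also shows that no computable function of the length of $u$ bounds the number of mutations needed in~(2).
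\end{remark}

We finish with a geometric form of the result.

\begin{corollary}\label{cor_geom}
No algorithm decides, given two smooth projective varieties over $\Q$ and a strong exceptional collection of vector bundles on each, whether the admissible subcategories generated by these collections are equivalent.
\end{corollary}

\begin{proof}
By a theorem of D.\,Orlov~\cite{Or}, every directed algebra is the endomorphism algebra of a strong exceptional collection of vector bundles on some smooth projective variety. The subcategory generated by such a collection is equivalent to the bounded derived category of the algebra~\cite{Bo}.

Given $u$, a realization of $\A_u$ can be found by enumerating varieties, bundles and linear maps over $\Q$. Indeed, smoothness, local freeness, Ext groups and composition of morphisms are all computable. So an algorithm as in the statement would decide condition (3) of Theorem~\ref{th_main}.
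\end{proof}

\end{document}
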